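\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\DD}{\mathbb D}
\newcommand{\Af}{\mathbb A_f}
\newcommand{\kA}{\mathcal A}
\newcommand{\kE}{\mathcal E}
\newcommand{\kG}{\mathcal G}
\newcommand{\kH}{\mathcal H}
\newcommand{\kR}{\mathcal R}
\newcommand{\kT}{\mathcal T}
\newcommand{\kU}{\mathcal U}
\newcommand{\lf}{\mathfrak f}
\newcommand{\lgg}{\mathfrak g}
\newcommand{\lnn}{\mathfrak n}
\newcommand{\lp}{\mathfrak p}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\pf}{\noindent{\it Proof. }}
\newcommand{\epf}{\hfill$\Box$\medskip}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}\ }

\newtheorem{theorem}{Theorem}[section]
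\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{The Equivalence Problem for High-Dimensional Knots\\ with Infinite Cyclic Group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Can an algorithm tell whether two knotted $n$-spheres in $S^{n+2}$ are equivalent? For $n\ge 3$ and arbitrary knot groups this is known to be impossible. We prove that it is possible, in every dimension $n\ge3$, when the knot groups are infinite cyclic. The knots need not be simple, stable or fibred. The proof also decides homotopy equivalence for all finite complexes with fundamental group $\ZZ$ whose Alexander modules are annihilated by a primitive polynomial.
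\end{abstract}

\section{Introduction}

Let $K$ be an $n$-knot, that is, an oriented locally flat PL $n$-sphere in the oriented sphere $S^{n+2}$. We suppose it given as a subcomplex of a PL triangulation. Two knots are equivalent if a PL homeomorphism of $S^{n+2}$ carries one to the other and preserves all orientations; this is the same as ambient isotopy. The exterior $X$ of $K$ has the homology of a circle, so the smallest possible knot group is
$$
\pi_1(X)\cong\ZZ .
$$

\noindent
\underline{The problem}: to decide whether two given knots with this group are equivalent.

\medskip
\noindent
Here is the earlier work on such questions.
\begin{enumerate}
\item For $n=1$ equivalence of arbitrary knots is decidable (see \cite{Mat}). For $n\ge3$ Nabutovsky and Weinberger \cite{NW1} showed that even the trivial knot cannot be recognized. Their proof uses complicated knot groups.

\item The same authors \cite{NW2} obtained recognition algorithms for simply connected manifolds of dimension at least five, and for embeddings of simply connected manifolds in codimension different from two. They combine the arithmeticity theorem of Sullivan and Wilkerson \cite{Sul2,Wil} with an algorithm of Grunewald and Segal \cite{GS}. They also point out that free abelian fundamental groups remain to be analysed.

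\item For knots with group $\ZZ$, the surgery theory of Browder, Lashof and Shaneson reduces the classification to homotopy theory (see \cite{LS,Ri}). The homotopy problem has been studied under strong further assumptions:
\begin{enumerate}
\item simple odd-dimensional knots are classified by Seifert matrices or by Blanchfield forms (Levine \cite{Lev}, Kearton \cite{Kea});
\item knots bounding an $r$-connected manifold with $3r\ge n+1\ge 6$ are classified in terms of stable homotopy theory (Farber \cite{Far});
\item certain homological conditions leave only finitely many knots (Hausmann \cite{Hau}).
\end{enumerate}
\end{enumerate}

The condition $\pi_1(X)\cong\ZZ$ says only that the infinite cyclic cover $\tilde X$ is simply connected, which is far from the stable range. To our knowledge, neither a classification nor a decision procedure was known for this class.

\begin{theorem}\label{main}
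There is an algorithm which, given $n\ge3$ and two $n$-knots with infinite cyclic groups, decides whether they are equivalent.
\end{theorem}

The hypothesis on the groups is a promise about the input. We give no bound for the running time.

The difficulty is that the groups $H_i(\tilde X)$ are usually not finitely generated, so the arithmeticity theorem does not apply. Instead we glue an equivalence from a rational part and $p$-adic parts, as in Sullivan's arithmetic square \cite{Sul1}. Following Wilkerson \cite{Wil}, we work with nilpotent simplicial groups. We show that the parts need only agree in a reductive quotient. The $p$-adic conditions that remain are open, but in general not compact. They turn out to be first-order definable, and this allows us to finish with a version of Kneser's method of neighbours \cite{Kn}.

\section{Main construction}

Put $\Lambda=\ZZ[t,t^{-1}]$. An element of $\Lambda$ is {\it primitive} if its coefficients have no common prime divisor. Varieties are reduced, and reductive groups may be disconnected.

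\begin{definition}
A connected finite simplicial complex $X$ with $\pi_1(X)=\langle t\rangle\cong\ZZ$ has \emph{finite rank} if $H_*(\tilde X;\ZZ)$ is annihilated by a primitive element of $\Lambda$. An \emph{admissible triple} $X\supset A\subset X'$ consists of three such complexes, together with a simple edge loop in $A$ which generates all three fundamental groups. We write $X\sim_A X'$ if there is a homotopy equivalence $X\to X'$ which is the identity on $A$.
\end{definition}

\begin{definition}\label{datum}
A \emph{gluing datum} $(I,(T_p))$ consists of
\begin{enumerate}
\item a closed $\QQ$-subvariety $I\subset\GL_r$ which over $\bar\QQ$ is a coset of a reductive subgroup;
\item for each prime $p$ an open, possibly empty, subset $T_p\subset I(\QQ_p)$ with $T_pT_p^{-1}T_p\subset T_p$.
\end{enumerate}
We require $T_p=I(\QQ_p)\cap\GL_r(\ZZ_p)$ for almost all $p$. A \emph{solution} is a point of $I(\QQ)$ lying in every $T_p$.
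\end{definition}

\begin{theorem}\label{glue}
The construction below attaches to an admissible triple an affine $\QQ$-variety $\kE$ and, if $\kE\neq\emptyset$, a gluing datum. We have $X\sim_A X'$ if and only if $\kE\ne\emptyset$ and the gluing datum has a solution.
\end{theorem}

The proof takes up the rest of this section. Computability is discussed in the next one.

\step{Step 1. Simplicial groups.}
Enlarge the given loop to a connected subgraph of $A$ which contains all vertices and no other cycle. Enlarge this in turn to such subgraphs of $X$ and $X'$. Their preimages in the universal covers are trees. Ordering the vertices and collapsing the trees, we get simply connected simplicial sets
$$
Y\supset B\subset Y'
$$
with one vertex. The group $\langle t\rangle$ acts freely away from the base point. An equivariant function $\tilde X\to\RR$ gives a homotopy equivalence $X\to|Y|\times_\ZZ\RR$. The same holds for $X'$, and the two functions can be chosen equal on $\tilde A$. Hence $X\sim_AX'$ if and only if there is an equivariant map $|Y|\to|Y'|$ which is the identity on $|B|$ and induces an isomorphism in homology.

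A {\it $t$-group} is a simplicial group with an automorphism $t$. All homomorphisms and homotopies will commute with $t$. Let $L$ be obtained from a $t$-group $L_0$ by freely attaching free orbits of generators, and let $Q\to Q'$ be a homomorphism of $t$-groups under $L_0$. We use two standard facts \cite[II.4]{Qu}.
\begin{itemize}
\item[(L1)] If $Q\to Q'$ is a weak equivalence, every homomorphism $L\to Q'$ under $L_0$ lifts to $Q$ up to homotopy rel $L_0$.
\item[(L2)] If $Q\to Q'$ is surjective, a homomorphism which lifts up to homotopy rel $L_0$ lifts exactly.
\end{itemize}

Let $F\supset F_B\subset F'$ be the Kan loop groups of $Y\supset B\subset Y'$ \cite[Ch.~V]{GJ}. They are connected free $t$-groups. If $d$ bounds the dimensions of $X$ and $X'$, they are built from finitely many orbits of generators of degree less than $d$. We identify a simplicial abelian group with its normalized complex. The abelianizations $C(Y)$, $C(B)$, $C(Y')$ of the loop groups are then the shifted reduced chain complexes. They are finite complexes of free $\Lambda$-modules.

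\step{Step 2. Nilpotent completions.}
Write $\gamma_i$ for the terms of the lower central series, and $\Lie_i$ for the degree $i$ part of the free Lie ring on a module. Over a principal ideal domain, $\Lie_i$ preserves weak equivalences between torsion-free simplicial modules. For free modules this is Dold's theorem \cite{Do}. A torsion-free module is a filtered colimit of free ones, so its canonical free simplicial resolution remains a resolution after applying $\Lie_i$. The general case follows by resolving degreewise and taking the diagonal.

Put $c=2^{d+1}$. Let $\lf$ be the Malcev Lie algebra of $F/\gamma_{c+1}F$. In each degree it is the free nilpotent Lie $\QQ$-algebra of class $c$ on the basis of $F$. We regard nilpotent Lie $\QQ$-algebras as groups by the Campbell--Hausdorff formula.

Let $R$ be $\ZZ$, $\ZZ_p$ or a field of characteristic zero. Let $F_R\subset\lf\otimes_\ZZ R$ be the subgroup generated by the elements $\lambda x$, with $\lambda\in R$ and $x$ in the basis. This is Hall's completion \cite{Ha}. It is closed under multiplication by elements of $R$. The lower central series of $\lf$ induces on it a filtration with quotients $\Lie_i(C(Y))\otimes R$. In particular $F_\ZZ=F/\gamma_{c+1}F$, and $F_R=\lf\otimes R$ for a field. Define $\lf'$ and $F'_R$ in the same way.

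A homomorphism $f:F\to F'_R$ extends uniquely to a homomorphism of Lie algebras, which maps $F_R$ to $F'_R$. We call $f$ an {\it $R$-equivalence} if it is a homomorphism under $F_B$ and its linear part $C(Y)\otimes R\to C(Y')\otimes R$ is a quasi-isomorphism. Then $F_R\to F'_R$ is a weak equivalence, because it is one on each quotient of the filtration.

\begin{lemma}\label{curtis}
We have $X\sim_AX'$ if and only if a $\ZZ$-equivalence exists.
\end{lemma}

\pf Homomorphisms $F\to F'$ under $F_B$ are the same as equivariant maps $Y\to\overline WF'$ under $B$. Here $\overline WF'$ is a Kan complex, and the natural map $Y'\to\overline WF'$ is a weak equivalence. The action on $Y$ is free outside $B$. So, by Step 1, $X\sim_AX'$ means that some such homomorphism is a quasi-isomorphism on abelianizations.

By Curtis' theorem \cite{Cu}, a connected free simplicial group $L$ satisfies $\pi_q(\gamma_jL)=0$ for $j\ge2^{q+1}$. Thus the kernel of $F'\to F'_\ZZ$ is $d$-connected. Every homomorphism $F\to F'_\ZZ$ under $F_B$ therefore lifts to $F'$, one orbit of generators at a time. \epf

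\step{Step 3. A finite-dimensional target.}
For $q\ge1$ let the {\it disc} $\DD^q$ be the $t$-group freely generated by one element $w$ of degree $q$ with $d_iw=1$ for $i>0$. Homomorphisms from $\DD^q$ to a $t$-group correspond to the elements of degree $q$ of its Moore complex. The abelianization of $\DD^q$ is the acyclic complex $\Lambda w\to\Lambda\,\partial w$.

The localization $\Lambda'$ of $\Lambda$ at the primitive elements is a principal ideal domain, and $C(Y')\otimes_\Lambda\Lambda'$ is acyclic. So this complex has a homogeneous basis of the form $\{w_j,\partial w_j\}$. Clearing denominators, we may assume $w_j\in C(Y')$. Let $D\subset C(Y')$ be the acyclic $\Lambda$-subcomplex spanned by this basis, and put
$$
M=C(Y')/D .
$$
In each degree $M$ is the cokernel of a square matrix with primitive determinant. This matrix is injective modulo every prime. Hence $M_q$ is torsion-free of finite rank over $\ZZ$, and all groups $M_q/pM_q$ are finite.

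Lift the $w_j$ to the Moore complex of $F'$. We get a homomorphism $\DD\to F'$ from a free product of discs. Let $\lnn$ be the quotient of $\lf'$ by the ideal generated by the image of $\DD$. The basis of $\DD_q$ is linearly independent modulo $[\lf'_q,\lf'_q]$, so it is part of a free generating set of $\lf'_q$. Thus $\lnn_q$ is a finite-dimensional free nilpotent Lie algebra, with lower central quotients $\Lie_i(M_q)\otimes\QQ$. Let $N_R$ be the image of $F'_R$ in $\lnn\otimes R$.

\begin{lemma}\label{model}
The lower central series of $\lnn$ induces on $N_R$ a filtration with quotients $\Lie_i(M)\otimes R$. The map $F'_R\to N_R$ is a surjective weak equivalence. An element of $\lnn$ lies in $N_\ZZ$ if and only if it lies in $N_{\ZZ_p}$ for all $p$.
\end{lemma}

\pf Let $\Gamma_i$ be the image of the $i$-th term of the filtration of $F'_R$. Then $\Gamma_i/\Gamma_{i+1}$ is a quotient of $\Lie_i(C(Y'))\otimes R$ in which the $R$-multiples of brackets with an entry from $D$ vanish. So it is a quotient of $\Lie_i(M)\otimes R$. This module is torsion-free, hence embeds in the $i$-th lower central quotient of $\lnn\otimes R$. It follows that $\Gamma_i/\Gamma_{i+1}=\Lie_i(M)\otimes R$ and that $(\Gamma_i)$ is the induced filtration.

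The second claim follows because $C(Y')\to M$ is a weak equivalence of torsion-free simplicial groups. For a torsion-free abelian group $P$, an element of $P\otimes\QQ$ lying in all $P\otimes\ZZ_p$ lies in $P$. This gives the third claim by induction along the filtration. \epf

\step{Step 4. The variety of equivalences.}
For a field $k\supset\QQ$ let $\kH(k)$ be the set of homomorphisms $z:F\to\lnn\otimes k$ under $F_B$. Such a $z$ is given by the images of finitely many generators, subject to polynomial equations which express the face relations. So $\kH$ is an affine $\QQ$-variety.

Consider the finite-dimensional spaces
$$
V=H_*(C(Y)/C(B))\otimes\QQ,\qquad V'=H_*(C(Y')/C(B))\otimes\QQ .
$$
They are the rational homology of the cones of $C(B)\to C(Y)$ and of $C(B)\to M$. The linear part of $z$ induces a map of these cones. We obtain a morphism
$$
h:\kH\longrightarrow\Hom(V,V') .
$$
Let $\kE\subset\kH$ be the affine open subset where $h(z)$ is invertible. Equivalently, the linear part of $z$ is a quasi-isomorphism over $k$.

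Let $\Omega_p\subset\kE(\QQ_p)$ consist of those $z$ which take values in $N_{\ZZ_p}$ and whose linear part $C(Y)\otimes\ZZ_p\to M\otimes\ZZ_p$ is a quasi-isomorphism. By Lemma~\ref{model}, (L1) and (L2), these are exactly the images of the $\ZZ_p$-equivalences. The same description holds over $\ZZ$. A complex of abelian groups is acyclic if it becomes so after tensoring with every $\ZZ_p$. Hence Lemmas~\ref{curtis} and~\ref{model} give
\begin{equation}\label{points}
X\sim_AX'\iff\mbox{some $z\in\kE(\QQ)$ lies in $\Omega_p$ for all $p$.}
\end{equation}

For $q\le d$ choose a basis of $\lnn_q$ which is adapted to the lower central series and consists of elements of $N_\ZZ$. This fixes coordinates on $\kH$. Assume from now on that $\kE\ne\emptyset$.

\begin{lemma}\label{open}
Each $\Omega_p$ is open in $\kE(\QQ_p)$. There are an integer $s_0>1$ and bases of $V$, $V'$ such that for $p\nmid s_0$
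$$
\Omega_p=\{z\in\kH(\QQ_p):\ z\mbox{ has coordinates in }\ZZ_p,\ \det h(z)\in\ZZ_p^\times\}.
$$
So $\Omega=\prod_p\Omega_p$ is open in the space $\kE(\Af)$ of finite adelic points.
\end{lemma}

\pf In degree $q\le d$ the group $N_{\ZZ_p}$ contains the products of $\ZZ_p$-multiples of the basis vectors, so it is open. A complex of torsion-free $\ZZ_p$-modules is acyclic if and only if it is acyclic over $\QQ_p$ and over $\FF_p$. For the cone of the linear part of $z$, the first condition holds throughout $\kE(\QQ_p)$ and the second is locally constant. Thus $\Omega_p$ is open.

Let $x_j\in\lnn_q$ be the images of representatives of the finitely many orbits in the basis of $F'_q$. Take $s_0$ divisible by $c!$ and, for $q\le d$, by all denominators of the structure constants of $\lnn_q$, of the matrices of $t^{\pm1}$ and of the $x_j$. For $p\nmid s_0$ the $\ZZ_p$-span of the basis is a $t$-invariant subgroup containing all $\ZZ_px_j$. So it contains $N_{\ZZ_p}$. Each of its elements is a product of $\ZZ_p$-multiples of basis vectors, so it equals $N_{\ZZ_p}$.

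Over $\QQ[t^{\pm1}]$ the complexes $C(Y)/C(B)$ and $C(Y')/C(B)$ are direct sums of two-term complexes, each given by a nonzero polynomial. Enlarge $s_0$ so that these decompositions hold over $\Lambda[1/s_0]$ and the extreme coefficients of the polynomials are units. The homology with coefficients in $\ZZ[1/s_0]$ is then free of finite rank, and we choose bases of it. By the five lemma, for $z$ with values in $N_{\ZZ_p}$ the linear part is a quasi-isomorphism if and only if $\det h(z)$ is a unit. \epf

\step{Step 5. Homogeneity.}

\begin{lemma}\label{homog}
There are a linear algebraic $\QQ$-group $\kG$ acting on $\kE$ from the right and a $\QQ$-homomorphism $e:\kG\to\GL(V)$ such that
\begin{enumerate}
\item $h(z\alpha)=h(z)e(\alpha)$;
\item $\kG(\bar\QQ)$ is transitive on $\kE(\bar\QQ)$;
\item each fibre of $h$ in $\kE(\bar\QQ)$ is contained in one orbit of the unipotent radical $\kR$ of $\kG$.
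\end{enumerate}
\end{lemma}

\pf We first enlarge the source, so that all our homomorphisms become surjective. In each positive degree choose a $\QQ$-basis of the Moore complex of $\lnn$. This gives a homomorphism $\DD'\to\lnn$ from a free product of discs. Its image spans $\lnn$, since $\pi_0(\lnn)=0$. Let $\lgg_0\subset\lgg$ be the class $c$ Malcev Lie algebras of $F_B*\DD'\subset F*\DD'$.

Put $k=\bar\QQ$, and denote extension of scalars by a subscript. The points of $\kH(k)$ are now the Lie homomorphisms $\lgg_k\to\lnn_k$ which extend a fixed surjection $\lgg_0\to\lnn$. The points of $\kE(k)$ are weak equivalences. Put $C=(C(Y)/C(B))\otimes\QQ$, and let $\pi:\lgg\to C$ be the projection which kills $\lgg_0$ and $[\lgg,\lgg]$.

Choose a nonzero $\Delta\in\QQ[t]$ which annihilates $V$ and $\lnn$. One polynomial suffices for all degrees, because each $M_q$ is a direct sum of terms of the finite normalized complex. Let $\lp$ be the quotient of $\lgg$ by the ideal generated by $\Delta\lgg$. Each $\lp_q$ is finite-dimensional, and all points of $\kH(k)$ factor through $\lp_k$.

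Consider the automorphisms of $\lp_k$ which commute with $t$ and fix the image of $\lgg_0$ pointwise. The generators of $\lgg$ over $\lgg_0$ and their face relations have degree less than $d$. So these automorphisms are the same as those of the truncation to degrees $\le d$. They form a linear algebraic $\QQ$-group, which acts on $\kH$ by composition.

Let $\End(C)$ be the algebra of $\QQ[t^{\pm1}]$-linear chain maps, and put
$$
\kA=\End(C)/\Delta\End(C).
$$
This finite-dimensional algebra acts on $V$. It acts faithfully on $C/\Delta C$, since $C$ is free. Let $\kG$ consist of those automorphisms $\alpha$ as above for which
\begin{itemize}
\item[(a)] the induced automorphism of $C_k/\Delta C_k$ is an element $\bar\alpha$ of $\kA_k$;
\item[(b)] $h(z\alpha)=h(z)e(\alpha)$ for all $z\in\kH(k)$, where $e(\alpha)$ is the action of $\bar\alpha$ on $V_k$.
\end{itemize}
This is a closed $\QQ$-subgroup. It preserves $\kE$ and satisfies 1. The condition $\bar\alpha\in1+\rad\kA_k$ defines a closed normal subgroup $\kU$. Its elements are unipotent on the abelianization of $\lp_k$, hence on $\lp_k$. So $\kU\subset\kR$.

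Let $z,z'\in\kE(k)$. By (L1) and (L2), $z'=z\varphi$ for an endomorphism $\varphi$ of $\lgg_k$ fixing $\lgg_0$. Let $\psi$ be the induced endomorphism of $C_k$. Then $h(z')=h(z)H_*(\psi)$, so $\psi$ is a chain homotopy equivalence. Let $\mathfrak a\subset\kA_k$ be the image of the ideal of null-homotopic maps. The class of $\psi$ in $\kA_k/\mathfrak a$ is a unit. Units lift along surjections of finite-dimensional algebras. So $\psi$ is homotopic to a chain map $\psi'$ whose class in $\kA_k$ is a unit.

If $h(z)=h(z')$, we can say more. Since $k[t^{\pm1}]$ is a principal ideal domain, a chain map which is zero in homology is homotopic to one which vanishes on the cycles. Such a map has its image in the cycles. Hence the maps which are zero in homology give an ideal of square zero in $\kA_k/\mathfrak a$, and $\psi-1$ belongs to it. The radical of $\kA_k$ maps onto the radical of $\kA_k/\mathfrak a$. So in this case we can choose $\psi'$ with class in $1+\rad\kA_k$.

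The homomorphism $(z,\pi):\lgg_k\to\lnn_k\times C_k$ is surjective, because $\lgg_0$ lies in $\ker\pi$ and maps onto $\lnn$. The homomorphism $(z',\psi\pi)$ has the lift $\varphi$, and it is homotopic to $(z',\psi'\pi)$ rel $F_B*\DD'$. By (L2) there is an endomorphism $\varphi'$ of $\lgg_k$ fixing $\lgg_0$ with
$$
z\varphi'=z',\qquad \pi\varphi'=\psi'\pi .
$$
The induced endomorphism $\alpha$ of $\lp_k$ is surjective on the abelianization, so it is an automorphism. It satisfies (a). It satisfies (b) by naturality of relative homology, since it comes from an endomorphism of $\lgg_k$. Thus $\alpha\in\kG(k)$ and $z\alpha=z'$. If $h(z)=h(z')$, then $\alpha\in\kU(k)$. \epf

\step{Step 6. The gluing datum.}
By Lemma~\ref{homog}, $I_0=h(\kE)$ is a coset of the closed $\QQ$-subgroup $G_0=e(\kG)=I_0^{-1}I_0$ of $\GL(V)$. Let $J$ be the radical of the $\QQ$-algebra whose extension to $\bar\QQ$ is the linear span of $G_0$. Put
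$$
\bar V=\bigoplus_i J^iV/J^{i+1}V .
$$
This is a semisimple $G_0$-module. So the image $G$ of $G_0$ in $\GL(\bar V)$ is reductive. The kernel of $G_0\to G$ is unipotent, hence is the unipotent radical $e(\kR)$ of $G_0$.

Define $\bar V'$ in the same way from the group $I_0I_0^{-1}\subset\GL(V')$. Every point of $I_0$ induces an isomorphism $\bar V\to\bar V'$. After choosing $\QQ$-bases, we get a surjective $\QQ$-morphism
$$
\bar h:\kE\longrightarrow I\subset\GL_r
$$
onto a coset $I$ of $G$. By Lemma~\ref{homog} its geometric fibres are exactly the $\kR$-orbits, so they are irreducible. It is smooth, being an equivariant map of homogeneous spaces in characteristic zero. Put
$$
T_p=\bar h(\Omega_p).
$$

Let us check Definition~\ref{datum}. The set $T_p$ is open by smoothness and Lemma~\ref{open}. Outside finitely many primes, $\bar h$ extends to a smooth surjection of integral models with geometrically irreducible fibres. The Lang--Weil estimate and Hensel's lemma show that it is surjective on $\ZZ_p$-points for almost all $p$. For almost all $p$ we therefore have $T_p=I(\QQ_p)\cap\GL_r(\ZZ_p)$.

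Let $z_1,z_2,z_3\in\Omega_p$. Lift them to $\ZZ_p$-equivalences $f_i$, viewed as weak equivalences $F_{\ZZ_p}\to F'_{\ZZ_p}$. By (L1) there is a homomorphism $g:F'\to F_{\ZZ_p}$ under $F_B$ such that $f_2g$ is homotopic rel $F_B$ to the canonical map. Extend $g$ to $F'_{\ZZ_p}$. Then $f_1gf_3$ is a $\ZZ_p$-equivalence, and it induces $h(z_1)h(z_2)^{-1}h(z_3)$ in relative homology. Hence $T_pT_p^{-1}T_p\subset T_p$.

If $X\sim_AX'$, applying $\bar h$ to a point as in (\ref{points}) gives a solution. Conversely, let $\gamma$ be a solution. The fibre $\bar h^{-1}(\gamma)$ is a homogeneous space of the unipotent $\QQ$-group $\kR$. So it is isomorphic over $\QQ$ to an affine space \cite{Ro}. The set $\Omega$ meets its space of finite adelic points in a nonempty open subset. Since $\QQ$ is dense in $\Af$, this subset contains a rational point. By (\ref{points}), $X\sim_AX'$. Theorem~\ref{glue} is proved. \epf

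\section{The local data at one prime}

Let us first see on a single module what happens at the primes dividing $s_0$.

\begin{example}
Let $P=\Lambda/(t^2-5t+3)$. As on every knot module, $t-1$ acts invertibly. The ring $P$ is obtained from the integers of $\QQ(\sqrt{13})$ by inverting one of the two primes above $3$. Hence
$$
P\otimes\ZZ_3\cong\QQ_3\oplus\ZZ_3 .
$$
The first summand is the line contracted by $t$, and it is not defined over $\QQ$. The automorphism group $\QQ_3^\times\times\ZZ_3^\times$ is open and not compact.
\end{example}

We describe such sets by formulas. A subset of $\QQ_p^a$ is {\it effectively definable} if we can compute a first-order formula of the language of valued fields which defines it. We use the following theorem.

\begin{theorem}[Ax \cite{Ax}]\label{ax}
There is an algorithm which decides whether a given sentence of the language of valued fields holds in $\QQ_p$ for all primes $p$.
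\end{theorem}

``The integer $s$ is a unit of the valuation ring'' is a sentence. So we can also decide whether a sentence holds in one given $\QQ_p$, or in all $\QQ_p$ with $p\nmid s$.

\begin{theorem}\label{effective}
From an admissible triple one can compute $\kE$. If $\kE\ne\emptyset$, one can also compute
\begin{enumerate}
\item equations of $I$;
\item an integer $s>1$ such that $T_p=I(\QQ_p)\cap\GL_r(\ZZ_p)$ for all $p\nmid s$;
\item a formula defining $T_p$, for each $p\mid s$.
\end{enumerate}
\end{theorem}

\pf The elements $w_j$ and their lifts are found by search. Choose elements of the basis of $F'_q$ which give a basis of $M_q\otimes\QQ$. Together with the basis of $\DD_q$ they freely generate $\lf'_q$. Any element of $\lf'_q$ can be rewritten in these generators by $c$ successive steps of linear algebra. This computes $\lnn_q$, the map $F'_q\to\lnn_q$, the action of $t$ and the simplicial operators, for $q\le d$.

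Smith normal forms over $\QQ[t^{\pm1}]$ then give $h$, together with the integer and the bases of Lemma~\ref{open}. Elimination theory and linear algebra give $\kE$, $I_0$, $G_0$, $\bar h$ and $I$. The group $\kG$ need not be computed. The remaining point is the following.

\begin{lemma}\label{definable}
For every prime $p$ and every $q\le d$, the subgroup $N=(N_{\ZZ_p})_q$ of $\lnn_q\otimes\QQ_p$ is effectively definable.
\end{lemma}

\pf Let $\lnn^{\pm}$ be the subspace of those $v\in\lnn_q\otimes\QQ_p$ for which $t^{\pm i}v\to0$ as $i\to\infty$. It is definable. Indeed, $v\in\lnn^\pm$ means that $f(t^{\pm1})v=0$ for a monic $f$ of degree $\dim\lnn_q$ whose other coefficients lie in $p\ZZ_p$. Since $N$ is open and $tN=N$, we have $\lnn^\pm\subset N$. With $x_j$ as in Lemma~\ref{open}, put
$$
\Sigma_m=\lnn^+\cup\lnn^-\cup\bigcup_{j,\ |i|\le m}\ZZ_p\,t^ix_j .
$$
Let $S_m\subset N$ be the set of products of $m$ elements of $\Sigma_m$. It is effectively definable. We claim that $S_m=N$ for large $m$.

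Let $M^\pm\subset M_q\otimes\ZZ_p$ be the image of $\lnn^\pm$. On $(M_q\otimes\QQ_p)/(M^++M^-)$ all eigenvalues of $t$ are $p$-adic units. So for some $m_0$ the module $M_q\otimes\ZZ_p$ is the sum of $M^+$, $M^-$ and the modules $\ZZ_p\,t^ix_j$ with $|i|\le m_0$.

Choose bases of $M^\pm$. By multilinearity, every element of $\Lie_l(M_q)\otimes\ZZ_p$ is a combination of the finitely many brackets of length $l$ in these basis vectors and these $t^ix_j$. The coefficient of a bracket lies in $\ZZ_p$, unless the bracket has an entry from $M^\pm$. In either case the coefficient can be absorbed into one entry. So each summand is the class of an iterated commutator of elements of $\Sigma_{m_0}$. Going down the filtration of Lemma~\ref{model}, we write every element of $N$ as a product of boundedly many elements of $\Sigma_{m_0}$. This proves the claim.

For $m\ge1$ the equality $S_m=N$ holds exactly when $S_m$ is a subgroup and $tS_m=S_m$. This is a first-order condition. So Theorem~\ref{ax} lets us find a suitable $m$. \epf

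It follows that $M_q\otimes\ZZ_p$, the image of $N$, is effectively definable. So are the finitely many cosets of $pM_q\otimes\ZZ_p$ in it. There are only finitely many $\Lambda$-linear chain maps $C(Y)/pC(Y)\to M/pM$, and we can list those which are quasi-isomorphisms. By the first paragraph of the proof of Lemma~\ref{open}, $\Omega_p$ is effectively definable for every $p$. Hence so is $T_p$.

For $p\nmid s_0$, Lemma~\ref{open} expresses the equality $T_p=I(\QQ_p)\cap\GL_r(\ZZ_p)$ by one sentence independent of $p$. This sentence holds for almost all $p$. We test the multiples $s$ of $s_0$ by Theorem~\ref{ax} until it holds for all $p\nmid s$. \epf

\section{Reduction to a problem on integer matrices}

It remains to find out whether a gluing datum has a solution. We reduce this to the following special case of Algorithm~A of Grunewald and Segal.

\begin{theorem}[See \cite{GS}]\label{gs}
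Let $W$ be an explicitly given algebraic representation of $\GL_r$ over $\QQ$. Let $v,v'\in W(\QQ)$ and $m\ge1$. One can decide whether $\delta v=v'$ for some $\delta\in\GL_r(\ZZ)$ with $\delta\equiv1\pmod m$.
\end{theorem}

The same holds for any prescribed residue $u\in\GL_r(\ZZ/m)$ of $\delta$. If $\det u\ne\pm1$, there is no such $\delta$. Otherwise we lift $u$ to $\delta_0\in\GL_r(\ZZ)$ and replace $v$ by $\delta_0v$.

\begin{theorem}\label{solve}
Given a gluing datum in the form 1--3 of Theorem~\ref{effective}, one can decide whether it has a solution.
\end{theorem}

\pf For $u\in\GL_r(\QQ_p)$ let $\ell_p(u)$ be the least $l\ge0$ such that $p^lu$ and $p^lu^{-1}$ have entries in $\ZZ_p$. This length is subadditive and bounded on compact sets. It is invariant under multiplication by $\GL_r(\ZZ_p)$ on both sides. The next lemma takes the place of compactness.

\begin{lemma}\label{halve}
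Let $H\subset\GL_r$ be a reductive $\QQ_p$-group and $U\subset H(\QQ_p)$ an open subgroup. There is a $\rho$ such that every $u\in U$ with $\ell_p(u)>\rho$ is a product of two elements of $U$ of smaller length.
\end{lemma}

\pf By the Cartan decomposition \cite[3.3]{Ti}, $H(\QQ_p)=\Xi\Theta\Xi$. Here $\Xi$ is a compact set and $\Theta$ is a finitely generated subgroup of a split torus. Let $U_0\subset U$ be a compact open subgroup. Cover $\Xi$ by finitely many cosets $U_0\xi$, and also by finitely many cosets $\eta U_0$. Then $U$ is the union of the sets $U_0(U\cap\xi\Theta\eta)U_0$.

If $U\cap\xi\Theta\eta$ is nonempty, it is a right coset of the group $\Theta_\xi=U\cap\xi\Theta\xi^{-1}$. The squares have finite index in $\Theta_\xi$. So every $u\in U$ can be written as
$$
u=(u_1b)(bfu_2),\qquad u_1,u_2\in U_0,\quad b\in\Theta_\xi ,
$$
with $f$ in a fixed finite subset of $U$. The group $\Theta_\xi$ is diagonalizable over $\QQ_p$, so $\ell_p(b^2)=2\ell_p(b)+O(1)$ on it. Therefore both factors have length $\frac12\ell_p(u)+O(1)$. \epf

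By Theorem~\ref{ax} we can decide whether all $T_p$ are nonempty. If not, there is no solution. Suppose they are. Put $G=I^{-1}I$ and $G'=II^{-1}$; these are reductive $\QQ$-groups. The set $U_p=T_pT_p^{-1}$ is an open subgroup of $G'(\QQ_p)$, and $T_p=U_pg$ for each $g\in T_p$. For $p\nmid s$ we have $U_p=G'(\QQ_p)\cap\GL_r(\ZZ_p)$. By search, using Theorem~\ref{ax}, we find
\begin{enumerate}
\item a power $m>1$ of $s$ such that, for $p\mid s$, the group $U_p$ contains all elements of $G'(\QQ_p)\cap\GL_r(\ZZ_p)$ congruent to $1$ modulo $m$;
\item an integer $\rho\ge0$ which satisfies Lemma~\ref{halve} for all $U_p$ with $p\mid s$.
\end{enumerate}
By induction on the length, each of these $U_p$ is generated by its elements of length at most $\rho$.

Let $K_m$ be the kernel of $\GL_r(\hat\ZZ)\to\GL_r(\ZZ/m)$. Put $T=\prod_pT_p$ and $U=\prod_pU_p$. Since $K_m\cap G'(\Af)\subset U$, we have
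\begin{equation}\label{saturated}
K_mT\cap I(\Af)=T .
\end{equation}

Consider the graph with vertex set $K_m\backslash\GL_r(\Af)$. We join $K_mg$ and $K_mg'$ if $\ell_p(g'g^{-1})$ is at most $\rho$ for $p\mid s$ and is zero for $p\nmid s$. Every vertex has the form $K_mua$ with $u\in\GL_r(\ZZ/m)$ and $a\in\GL_r(\QQ)$. In other words, it is a lattice in $\QQ^r$ with a basis modulo $m$. A vertex has finitely many neighbours, and we can list them. The group $\GL_r(\QQ)$ acts on the graph from the right.

Let $\kT$ be the set of vertices $K_mg$ with $g\in T$. It has the following properties.
\begin{enumerate}
\item[(i)] Membership in $\kT$ is decidable. For $K_mua$ it means that $a\in\GL_r(\ZZ[1/s])$ and that, for each $p\mid s$, the set $T_pa^{-1}$ contains an element of $\GL_r(\ZZ_p)$ congruent to $u$ modulo $m\ZZ_p$.

\item[(ii)] The subgraph spanned by $\kT$ is connected. This follows from $T=Ug$ and the choice of $\rho$.

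\item[(iii)] If $\gamma\in G(\QQ)$ moves one vertex of $\kT$ into $\kT$, then $\kT\gamma=\kT$. Indeed, let this vertex be $K_mg$ with $g\in T$. Then $g\gamma\in T$ by (\ref{saturated}), so $T\gamma=Ug\gamma=T$.

\item[(iv)] $\kT$ meets only finitely many $G(\QQ)$-orbits. Indeed, $T\subset gG(\Af)$, and the group $K'=g^{-1}K_mg\cap G(\Af)$ is compact and open in $G(\Af)$. By Borel's theorem \cite[5.1]{Bo} the set $K'\backslash G(\Af)/G(\QQ)$ is finite.
\end{enumerate}

Since $G$ is reductive, $\GL_r/G$ is affine. So $G$ is the stabilizer of a rational vector $\tau$ in some representation of $\GL_r$, and we find one by search. The vector $\tau'=g\tau$ does not depend on $g\in I(\bar\QQ)$. Hence it is rational, and $I=\{g:g\tau=\tau'\}$. Theorem~\ref{gs} now decides two questions.
\begin{enumerate}
\item[(A)] Does the coset $K_mua$ contain a point of $I(\QQ)$? This asks for $\delta\in\GL_r(\ZZ)$ with $\delta\equiv u$ and $\delta a\tau=\tau'$.
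\item[(B)] Is $K_mua\gamma=K_mu'a'$ for some $\gamma\in G(\QQ)$? Putting $\delta=a\gamma a'^{-1}$, this asks for $\delta\in\GL_r(\ZZ)$ with $\delta\equiv u^{-1}u'$ and $\delta a'\tau=a\tau$.
\end{enumerate}

The algorithm runs as follows. Start a list with one vertex of $\kT$, found by (i). Suppose a listed vertex has a neighbour in $\kT$ whose $G(\QQ)$-orbit contains no listed vertex; we can test this by (i) and (B). Then add that neighbour to the list. By (iv) the process stops.

By (iii), the set of vertices of $\kT$ whose orbit contains a listed vertex is now closed under passing to neighbours in $\kT$. By (ii) it is all of $\kT$. By (\ref{saturated}), a solution exists exactly when (A) has a positive answer for some vertex of $\kT$. This answer is constant on $G(\QQ)$-orbits. So it is enough to apply (A) to the finitely many listed vertices. \epf

Theorems~\ref{glue}, \ref{effective} and~\ref{solve} together give the first part of the following result.

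\begin{theorem}\label{homotopy}
There is an algorithm which decides, for an admissible triple, whether $X\sim_AX'$. There is also an algorithm which decides whether two complexes of finite rank are homotopy equivalent.
\end{theorem}

For the second part, find an edge loop generating $H_1$ in each complex and attach its mapping cylinder. Identify the two free ends with one circle $A$. The complexes are homotopy equivalent if and only if $X\sim_AX'$ for one of the two relative orientations of these ends.

\section{Knots with infinite cyclic group}

Let $n\ge3$, and let $K$ be an $n$-knot with group $\ZZ$. By \cite{Wa}, $K$ has a normal disc bundle, which is trivial since $H^2(S^n)=0$. So we can find by search an orientation-preserving PL embedding $S^n\times D^2\to S^{n+2}$ which maps $S^n\times0$ onto $K$ with degree one. It identifies the boundary of the exterior $X$ with
$$
A=S^n\times S^1 .
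$$
Do the same for a second knot $K'$ with group $\ZZ$. After subdivision, $A$ is a common subcomplex of $X$ and $X'$, and a meridian is a simple edge loop in it.

This triple is admissible. Indeed, $X$ is a homology circle, so $t-1$ is surjective on the finitely generated $\Lambda$-module $\bigoplus_{i>0}H_i(\tilde X)$. By Nakayama's lemma this module is annihilated by some $f\in\Lambda$ with $f(1)=1$. The primitive element $(t-1)f$ annihilates $H_*(\tilde X)$. The same argument applies to $X'$, and $H_*(\tilde A)$ is annihilated by $t-1$.

The next lemma is a form of the reduction due to Browder, Lashof and Shaneson (see \cite{LS,Ri}). We include a proof, since the identification of the boundaries matters.

\begin{lemma}\label{surgery}
The knots $K$ and $K'$ are equivalent if and only if $X\sim_AX'$.
\end{lemma}

\pf Suppose the knots are equivalent. By uniqueness of regular neighbourhoods, we may assume that the equivalence matches the two copies of $S^n\times D^2$. It then restricts to a homeomorphism $X\to X'$. Let $\phi$ be the induced self-map of $A$; it has degree one.

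The first component $A\to S^n$ of $\phi$ extends over $S^n\times D^2$ and has degree one on the core. So it is homotopic to the projection. Since $\phi$ has degree one, its second component $A\to S^1$ defines the same class in $H^1(A)$ as the other projection. Hence $\phi$ is homotopic to the identity, and homotopy extension gives $X\sim_AX'$.

Conversely, let $f:X\to X'$ be a homotopy equivalence which is the identity on $A$. It is simple, since ${\rm Wh}(\ZZ)=0$. In the topological surgery sequence of $X'$ relative to the boundary, the obstruction maps are the assembly maps
$$
H_j(X';\mathbb L\langle1\rangle)\longrightarrow H_j(S^1;\mathbb L\langle1\rangle)=L_j(\ZZ)\oplus L_{j-1}(\ZZ)\longrightarrow L_j(\Lambda),\qquad j=n+2,\ n+3
$$
(see \cite{Ra}). The first arrow is bijective because $X'\to S^1$ is a homology equivalence. The second is bijective by Shaneson's theorem \cite{Sh}. As $n+2\ge5$, the structure set is a point. So $f$ is homotopic rel $A$ to a homeomorphism.

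The obstruction to isotoping this homeomorphism rel $A$ to a PL one \cite{KS} lies in
$$
H^3(X,A;\ZZ/2)\cong H_{n-1}(X;\ZZ/2)=0 .
$$
Extending the resulting PL homeomorphism by the identity of $S^n\times D^2$, we obtain an equivalence of the knots. \epf

Lemma~\ref{surgery} and Theorem~\ref{homotopy} prove Theorem~\ref{main}.

\begin{corollary}
Let $n\ge3$.
\begin{enumerate}
\item One can decide whether an $n$-knot with group $\ZZ$ is invertible, and whether it is positively or negatively amphicheiral.
\item There is an algorithm which lists the $n$-knots with group $\ZZ$ so that each equivalence class occurs exactly once. The position in this list is a computable complete invariant.
\end{enumerate}
\end{corollary}

\pf For 1, compare the knot with those obtained from it by changing orientations. For 2, note that being a PL sphere, having a product neighbourhood and having group $\ZZ$ can each be confirmed by a finite search. So the knots with group $\ZZ$ can be enumerated. Theorem~\ref{main} removes the repetitions and locates any given knot in the list. \epf

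The finite rank hypothesis was used in Step 3 to make the target finite-dimensional. It has no direct counterpart for the universal cover of a link exterior. We therefore leave the following question open.

\begin{question}
Is equivalence decidable for links of $n$-spheres in $S^{n+2}$, $n\ge3$, whose group is free on a set of meridians?
\end{question}

\end{document}
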